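\documentclass[12pt]{amsart}

\usepackage{amssymb}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\proj}{{\mathbb P}}

\begin{document}

\title[Rational points of elliptic $K3$ surfaces]{On the closure of the rational points of elliptic $K3$ surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider potential density on elliptic $K3$ surfaces for the topologies of local fields.
We show that, over every sufficiently large number field and for every finite set of places,
the closure of the rational points has an interior point.
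We also prove that every elliptic $K3$ surface is dominated by
a $K3$ surface with two genus one fibrations, one of which is not isotrivial.
\end{abstract}

\maketitle

\section{Introduction}\label{sec1}

This note is concerned with the approximation of local points of a $K3$ surface by rational points.
Let $X$ be a $K3$ surface over a number field $K$.
Skorobogatov \cite{Sk} conjectured that $X(K)$ is dense in the Brauer--Manin set of $X$.
This set is open in the space of adelic points, by the finiteness theorem of \cite{S-Z}.
The conjecture therefore predicts a positive answer to the following topological form of the potential density problem.

\begin{problem}\label{problem}
Let $X$ be a $K3$ surface over a number field.
Is there a finite extension $k$ of the ground field such that,
for every finite extension $K$ of $k$ and every finite set $S$ of places of $K$,
the closure of $X(K)$ in $\prod_{v\in S}X(K_v)$ has an interior point?
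\end{problem}

For the Zariski topology, potential density was proved for all elliptic $K3$ surfaces by Bogomolov and Tschinkel \cite{B-T}.
When there are two fibrations, Gvirtz-Chen and Mezzedimi \cite{G-M} strengthened it to the potential Hilbert property.
For the finer topologies, density is known for particular surfaces over $\Q$.
Logan, McKinnon and van Luijk \cite{L-M-L} treated diagonal quartics at the real place,
and Swinnerton-Dyer \cite{SD} treated some of them at the prime $2$.
Pannekoek \cite{Pa} and, very recently, Konstantinou, Navone and Spencer \cite{K-N-S}
proved $p$-adic density for certain Kummer surfaces of products of elliptic curves.
Our main result solves Problem \ref{problem} for every $K3$ surface which is elliptic,
that is, which has a genus one fibration over $\Qbar$.

\begin{theorem}\label{main}
Let $X$ be an elliptic $K3$ surface over a number field.
Then the ground field has a finite extension $k$ with the following property.
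For every finite extension $K$ of $k$ and every finite set $S$ of finite places of $K$,
there is a nonempty open set $\Omega\subset\prod_{v\in S}X(K_v)$ such that
the closure of $X(K)$ in $\prod_{v\mid\infty}X(K_v)\times\prod_{v\in S}X(K_v)$ contains
$\prod_{v\mid\infty}X(K_v)\times\Omega$.
\end{theorem}

Nothing is assumed about the Picard number, the Mordell--Weil rank or the singular fibers.
The set $S$ may contain small primes, ramified primes and primes of bad reduction,
and $k$ does not depend on it.
On the other hand, the theorem falls short of Skorobogatov's conjecture.
We do not determine the closure, we give no lower bound for the size of $\Omega$,
and we say nothing about non-elliptic $K3$ surfaces.

The difficulty is one of dimension.
In \cite{B-T} the rational points are obtained as fiberwise multiples of the points of a rational multisection.
If $S$ is the set of places above $p$ and $N=[K:\Q]$,
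these points depend on $N+1$ parameters in $\Q_p$,
whereas $\prod_{v\in S}X(K_v)$ has dimension $2N$.
This is enough only when $K=\Q$.
We find the missing parameters in three steps:
$(1)$ we replace $X$ by a $K3$ surface which dominates it and has two fibrations;
$(2)$ we apply the multiplication maps of the two fibrations alternately to a rational curve,
and interpolate the multipliers $p$-adically as in Skolem's method;
$(3)$ we express the derivatives with respect to the multipliers as elliptic logarithms,
and prove their independence by means of Manin's differential equation \cite{Mn}.

The surface in step $(1)$ is a torsor, which maps to $X$ by fiberwise multiplication.
Such maps were used in \cite{B-T} to construct rational multisections,
and by Ma \cite{Ma} to realize inclusions of transcendental lattices by rational maps.
Here they serve to create a second fibration (Theorem \ref{cover}).
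The rational points that we construct lie on rational curves,
so we also obtain an approximation theorem for rational curves (Theorem \ref{curves}).
Its archimedean part, which rests on the Betti coordinates of a multisection,
is close to the work of Chen and Lewis \cite{C-L}.

A \emph{fibration} of a $K3$ surface will always be a genus one fibration over $\proj^1$, not necessarily with a section.
We write $NS_X$ and $T_X$ for the N\'eron--Severi lattice and the transcendental lattice of $X$,
and $\rho(X)$ for the Picard number.
The discriminant group of a lattice $M$ is written $D_M$.
The symbols $U$ and $E_8$ stand for the hyperbolic plane and the negative-definite root lattice,
and $U(\ell)$ is $U$ with its form multiplied by $\ell$.
A \emph{rational curve} may be singular.

\section{Covers with two fibrations}\label{sec2}

In this section the ground field is $\Qbar\subset\C$.
Let $Y$ be a $K3$ surface with a fibration whose fiber class is $F$.
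The \emph{index} of the fibration is the positive generator of $(F,NS_Y)\subset\Z$.
The associated Jacobian fibration is again a $K3$ surface.
We recall the relation between torsors and transcendental lattices.

\begin{proposition}[\cite{Mu}, \cite{Ca}, \cite{Hu} Chapter 11]\label{torsors}
Let $J$ be a $K3$ surface with a fibration having a section.

$(1)$ The fibered $K3$ surfaces with Jacobian $J$, regarded as torsors,
form a group isomorphic to ${\rm Hom}(T_J,\Q/\Z)$.
The torsor $J_\alpha$ attached to $\alpha$ has index equal to the order of $\alpha$.
For $m\ne0$, fiberwise multiplication by $m$ is a dominant rational map $J_\alpha\dashrightarrow J_{m\alpha}$.

$(2)$ Let $Y=J_\alpha$ have fiber class $F$ and index $t$.
There is a natural embedding $T_Y\subset T_J$ of lattices which preserves the Hodge structures,
and its image is $\ker\alpha$.
The subgroup $T_J/T_Y$ of $D_{T_Y}\simeq D_{NS_Y}$ is generated by $F/t$.
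\end{proposition}

These facts are usually stated over $\C$.
They hold over $\Qbar$ because the group of torsors is the Brauer group of $J$,
which is not changed by the extension from $\Qbar$ to $\C$.
Isotrivial fibrations will be detected by the next lemma.

\begin{lemma}\label{isotrivial}
Let $J$ be a $K3$ surface with an isotrivial fibration having a section.
If $\rho(J)\le17$, or if there is a fiber of type $II^{\ast}$,
then $T_J$ has a Hodge isometry of order $3$ or $4$.
\end{lemma}

\begin{proof}
If the $j$-invariant is different from $0$ and $1728$, every singular fiber is of type $I_0^{\ast}$.
There are then four of them, and $\rho(J)\ge18$.
So in our situation $j=0$ or $1728$.
The extra automorphism of the Weierstrass equation multiplies the $2$-form of $J$
by a root of unity of order $3$ or $4$, and it acts on $T_J$ with the same order.
\end{proof}

\begin{theorem}\label{cover}
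Let $X$ be an elliptic $K3$ surface.
There is a dominant rational map $Y\dashrightarrow X$ from a $K3$ surface $Y$
which has two distinct fibrations, at least one of them non-isotrivial.
\end{theorem}

\begin{proof}
Write $X=J_\alpha$, and put $T=T_J$ and $n={\rm rk}\,T$.
The Hodge endomorphisms of $T\otimes\Q$ form a number field (\cite{Za}),
so the Hodge isometries of finite order form a finite group $G$.
Let $\ell$ be a large prime.
Then $\ell$ is prime to $2|G|$ and to the order of $\alpha$,
and $T\otimes\Z_\ell$ is unimodular and $G$-stable.

If $\zeta\in G$ has order at least $3$, its characteristic polynomial is
a power of a cyclotomic polynomial of degree at least $2$.
Hence its eigenspaces in $T/\ell T$ have dimension at most $n/2$.
As $\ell$ is large, we can choose a nonzero vector $b\in T/\ell T$
which is not an eigenvector of any such $\zeta$.
When $n\ge5$ there are at least $\ell^{n-1}/2$ isotropic vectors, and we take $b$ to be isotropic.

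Let $\beta=(b,\cdot)/\ell\in{\rm Hom}(T,\Q/\Z)$,
let $\alpha'$ be the multiple of $\alpha$ with $\ell\alpha'=\alpha$,
and put $Y=J_{\alpha'+\beta}$.
By Proposition \ref{torsors}, the surface $Y$ dominates $X$,
its given fibration has index divisible by $\ell$, and
\begin{equation}\label{kernel}
T_Y\otimes\Z_\ell=\{\,x\in T\otimes\Z_\ell \mid (b,x)\equiv0 \bmod \ell\,\}.
\end{equation}
By the choice of $b$, this lattice is not stable under any element of $G$ of order at least $3$.
We will find a non-isotrivial fibration of $Y$ different from the given one.
Recall that a primitive isotropic vector of $NS_Y$ becomes a fiber class
after a change of sign and reflections in $(-2)$-vectors,
and that these reflections act trivially on $D_{NS_Y}$.

Suppose first that $\rho(Y)\ge18$.
Since $D_{NS_Y}$ is generated by four elements,
$NS_Y$ has $U\oplus E_8$ as an orthogonal summand (\cite{Ni} Corollary 1.13.5).
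Thus $Y$ has a fibration with a section and a fiber of type $II^{\ast}$.
It is not the given fibration, because its index is $1$.
It is not isotrivial, by Lemma \ref{isotrivial} and the property of \eqref{kernel} just noted.

Suppose next that $\rho(Y)\le17$, so that $b$ is isotropic.
By Hensel's lemma $b$ lifts to an isotropic vector of $T\otimes\Z_\ell$.
Hence \eqref{kernel} is the orthogonal sum of $U(\ell)$ and a unimodular lattice.
The $\ell$-part of $D_{T_Y}\simeq D_{NS_Y}$ is therefore a hyperbolic plane over $\Z/\ell$,
and $NS_Y\otimes\Z_\ell$ is also the orthogonal sum of $U(\ell)$ and a unimodular lattice.
Let $e_1,e_2$ be the standard basis of this summand $U(\ell)$.
The only isotropic subgroups of order $\ell$ are $\langle e_1/\ell\rangle$ and $\langle e_2/\ell\rangle$.
We may assume that the first is the $\ell$-part of $T/T_Y$.

There is a primitive isotropic vector of $NS_Y$ congruent modulo $\ell$ to a unit multiple of $e_2$.
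Indeed, the quadric of isotropic lines has a rational point.
It satisfies weak approximation when $\rho(Y)\ge3$, and consists of two rational points when $\rho(Y)=2$.
We obtain a fibration of $Y$, with Jacobian $J'$ say,
for which the $\ell$-part of $T_{J'}/T_Y$ is $\langle e_2/\ell\rangle$.
It differs from the given fibration, and
\begin{equation*}
(T\otimes\Z_\ell)\cap(T_{J'}\otimes\Z_\ell)=T_Y\otimes\Z_\ell.
\end{equation*}
If it were isotrivial, Lemma \ref{isotrivial} would give an element of $G$ of order $3$ or $4$ preserving $T_{J'}$.
That element would preserve the intersection above, which is impossible.
\end{proof}

\section{Independence of elliptic logarithms}\label{sec3}

Let $E$ be an elliptic curve over $\C(t)$ with nonconstant $j$-invariant,
and let $\eta$ be a nonzero invariant differential on $E$.
We spread $E$ out to an elliptic scheme over a Zariski open set $B\subset\C$.
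The periods of $\eta$ form a local system $\Lambda$ of rank $2$ on $B$.
Its monodromy group has finite index in ${\rm SL}_2(\Z)$, so $\Lambda\otimes\C$ is irreducible.
It is the sheaf of solutions of the Picard--Fuchs operator
\begin{equation*}
L=\partial^2+c_1\partial+c_0,\qquad \partial=d/dt,\quad c_0,c_1\in\C(t).
\end{equation*}
A \emph{complex logarithm} of $P\in E(\C(t))$ is a branch of the multivalued function $\int_O^{P(t)}\eta$.
We need the following form of Manin's theorem of the kernel, and include the short proof.

\begin{lemma}[\cite{Mn}]\label{Manin}
If $P$ has infinite order, no complex logarithm of $P$ is
the sum of a rational function and a $\C$-linear combination of periods.
\end{lemma}

\begin{proof}
The monodromy of the logarithm defines a class in $H^1(\pi_1(B),\Lambda)$.
If the logarithm has the stated form, this class vanishes after tensoring with $\C$, and so it is torsion.
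A nonzero multiple $mP$ then has a single-valued logarithm on $B$.
Dividing this logarithm by $n$ gives a holomorphic section of the finite \'etale cover $[n]^{-1}(mP)\to B$,
and such a section is algebraic.
Thus $mP$ is divisible by every $n$ in the finitely generated group $E(\C(t))$.
This forces $P$ to be torsion.
\end{proof}

Now let $E$, $\eta$ and $P$ be defined over $\Qbar_p(t)$, with $j(E)$ still nonconstant.
Let $t_0\in\Qbar_p$ be a point at which $E$ has good reduction and $\eta$ is regular and nonzero.
For $t$ near $t_0$ we have the $p$-adic logarithm $\log P(t)\in{\rm Lie}(E_t)$.
The function $\lambda(t)=\eta(\log P(t))$ is given by a convergent power series in $t-t_0$,
which we call the \emph{$p$-adic logarithm of $P$ at $t_0$}.
We fix an isomorphism of fields $\Qbar_p\simeq\C$ and use it to identify $\Qbar_p(t)$ with $\C(t)$.

\begin{lemma}\label{equation}
Let $P$ have infinite order.
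Then $L\lambda$ is a rational function, and $\lambda$ is not.
\end{lemma}

\begin{proof}
Multiplying $\eta$ by a rational function does not affect the assertion.
So we take a Weierstrass equation with good reduction at $t_0$ and its standard differential.
Put $z=-x/y$ and write $\eta=u\,dz$.
Extend $\partial$ to the function field of $E$ by $\partial z=0$.
Since $L$ annihilates the de Rham class of $\eta$, we have $Lu=\partial w/\partial z$ for a rational function $w$ on $E$.
Let $\theta(t,z)=\int_0^z u\,dz$ be the logarithm of the formal group.
After adding a function of $t$ to $w$, we have $L\theta=w$ as formal series in $z$.
Writing $z',z''$ for the derivatives of a function $z(t)$, the chain rule gives
\begin{equation}\label{chain}
L\bigl(\theta(t,z(t))\bigr)
=w+(2\,\partial u+c_1u)\,z'+\frac{\partial u}{\partial z}\,z'^2+u\,z''.
\end{equation}
For all but finitely many $Q\in E(\C(t))$ we can substitute the coordinates of $Q$ in the right side,
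and we obtain a rational function $\mu(Q)$ of $t$.

Choose $m>0$ such that $\mu(mP)$ is defined and such that, for $t$ near $t_0$,
the point $mP(t)$ lies in the $p$-adic domain of convergence of $\theta$.
Then $m\lambda(t)=\theta(t,z(mP(t)))$, and \eqref{chain} shows that $L(m\lambda)=\mu(mP)$.
Over $\C$, the series $\theta$ continues analytically to the multivalued integral of $\eta$,
and the identity $L\theta=w$ persists under continuation.
Hence a complex logarithm of $mP$ satisfies the same equation.
If $\lambda$ were rational, the difference between this complex logarithm and $m\lambda$
would be a solution of $L$, that is, a $\C$-linear combination of periods.
This contradicts Lemma \ref{Manin}.
\end{proof}

\begin{proposition}\label{independence}
Let $E_1,\dots,E_N$ be elliptic curves over $\Qbar_p(t)$
whose $j$-invariants have pairwise distinct positive degrees.
For each $i$ let $\eta_i$ be a nonzero invariant differential on $E_i$, and let $P_i$ be a point of infinite order.
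Then the $p$-adic logarithms $\lambda_1,\dots,\lambda_N$ of these points,
at any $t_0$ where they are all defined as above, are linearly independent over $\Qbar_p$.
\end{proposition}

\begin{proof}
Let $\mathcal{D}=\Qbar_p(t)[\partial]$ be the ring of differential operators,
and let $L_i$ be the Picard--Fuchs operator of $(E_i,\eta_i)$.
The module $\mathcal{D}/\mathcal{D}L_i$ is simple, because the monodromy of $L_i$ is irreducible.

These modules are pairwise non-isomorphic.
Otherwise the complex period local systems of some $E_i$ and $E_{i'}$, with $i\ne i'$,
would be isomorphic on a Zariski open set.
The space of homomorphisms between the rational local systems would then have dimension $1$.
By the theorem of the fixed part (\cite{De} Section 4.1) it is a Hodge structure of weight $0$,
hence of type $(0,0)$.
So $E_i$ and $E_{i'}$ would be isogenous.
But isogenous curves have $j$-invariants of the same degree,
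since the two projections of a modular curve $X_0(n)$ to the $j$-line have the same degree.

Consider the $\mathcal{D}$-module $\Qbar_p((t-t_0))/\Qbar_p(t)$.
By Lemma \ref{equation}, the class of $\lambda_i$ generates a nonzero quotient of $\mathcal{D}/\mathcal{D}L_i$,
hence a submodule isomorphic to it.
A sum of pairwise non-isomorphic simple submodules is direct, and the assertion follows.
\end{proof}

\section{Approximation by rational curves}\label{sec4}

Let $Y$ be a $K3$ surface over $\Qbar$ with two distinct fibrations $f$ and $f'$, of which $f$ is non-isotrivial.
Let $F,F'$ be the fiber classes and let $\omega$ be a nonzero $2$-form on $Y$.
Fix an ample line bundle $H$ with $d=(H,F)\ge2$.
For a point $y$ of a smooth fiber $Y_b$ of $f$ we put
\begin{equation*}
P(y)=\mathcal{O}(dy)\otimes H^{-1}\in{\rm Pic}^0(Y_b),\qquad
\varphi_n(y)=y+nP(y)\quad(n\in\Z).
\end{equation*}
The map $\varphi_n$ is defined and \'etale on the union of the smooth fibers, and $\varphi_0$ is the identity.
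We have
\begin{equation}\label{multiplier}
P(\varphi_n(y))=(1+dn)P(y),\qquad \varphi_n^{\ast}\omega=(1+dn)\,\omega.
\end{equation}
Define $P'$ and $\varphi'_n$ in the same way for $f'$, and put $\psi=\varphi'_1$.
Then $\psi^{\ast}\omega=a\,\omega$ with $a=1+(H,F')\ge2$.

We say that a rational curve $R\subset Y$ is \emph{special for $f$} if it lies in a fiber of $f$,
or if the value of $P$ at the generic point of $R$ is torsion.
We use the same word for $f'$.

\begin{lemma}\label{special}
For each of the two fibrations, only finitely many rational curves are special.
\end{lemma}

\begin{proof}
A rational curve in a fiber is a component of one of the finitely many singular fibers.
Let $R$ be a horizontal rational curve which gives a torsion point of order $m$.
It suffices to bound $m$, because the points of order $m$ form a curve.
If the fibration is non-isotrivial, $R$ dominates the modular curve $X_1(m)$, so $m\le12$.
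Suppose that it is isotrivial.
A nontrivial automorphism of an elliptic curve fixes only points of order at most $3$.
So if $m\ge4$, the pullback of the fibration to $R$ has trivial monodromy, and it also has a section.
It is then birational to the product of $R$ and an elliptic curve.
This is impossible, as $Y$ is not uniruled.
\end{proof}

By \cite{C-G-L}, a $K3$ surface in characteristic zero contains infinitely many rational curves.
So we can fix a morphism $g_0:\proj^1\to Y$ whose image is a curve that is not special for $f'$.
Put $g_e=\psi^e\circ g_0$ for $e\ge0$.

\begin{lemma}\label{sequence}
There are integers $e_1<e_2<\cdots$ such that the images of the maps $h_i=g_{e_i}$ are not special for $f$,
and the degrees of the maps $f\circ h_i$ are strictly increasing.
\end{lemma}

\begin{proof}
We have $f'\circ g_e=f'\circ g_0$ and $P'\circ g_e=a^e\,(P'\circ g_0)$, so the maps $g_e$ are pairwise distinct.
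Only finitely many maps with a given nonconstant composite with $f'$ can have the same image.
Hence the images $R_e$ of the $g_e$ form an infinite set, on which $(F',R_e)$ is bounded.
Since $(F+F')^2>0$, the Hodge index theorem shows that there are only finitely many classes $C$
with $C^2\ge-2$ and $|(F+F',C)|$ below a given bound.
Each class contains finitely many rational curves, because $Y$ is not uniruled.
Therefore $(F,R_e)$ is unbounded, and we conclude by Lemma \ref{special}.
\end{proof}

Let $k$ be a totally imaginary number field over which $Y$, $f$, $f'$, $\omega$, $H$ and $g_0$ are defined.
Let $K$ be a nonzero finite \'etale $k$-algebra, and let $\Sigma$ be a nonempty finite set of prime numbers.
We write
\begin{equation*}
K_p=K\otimes_{\Q}\Q_p,\qquad K_\Sigma=\prod_{p\in\Sigma}K_p,\qquad K_\infty=K\otimes_{\Q}\R.
\end{equation*}
Each of these is a finite product of local fields, and the factors of $K_\infty$ are all isomorphic to $\C$.
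By a \emph{$k$-curve} on a $k$-variety we mean a nonconstant $k$-morphism from $\proj^1$ to it.

\begin{proposition}\label{padic}
The union of the sets $g(\proj^1(K_\Sigma))$, where $g$ runs over the $k$-curves on $Y$,
is dense in some nonempty open subset of $Y(K_\Sigma)$.
\end{proposition}

\begin{proof}
Put $N=\dim_{\Q}K$ and $\psi_i=\psi^{e_{i+1}-e_i}$, so that $h_{i+1}=\psi_i\circ h_i$.
For $\mathbf{n}=(n_1,\dots,n_N)\in\Z^N$ consider the composite
\begin{equation}\label{word}
h_{\mathbf{n}}=\varphi_{n_N}\circ\psi_{N-1}\circ\varphi_{n_{N-1}}\circ\cdots\circ\psi_1\circ\varphi_{n_1}\circ h_1.
\end{equation}
We have $h_{\mathbf{0}}=h_N$.
We will show that \eqref{word} can be interpolated by a submersion at each prime of $\Sigma$.

Let $t$ be the affine coordinate on $\proj^1$.
Let $E_i$ be the elliptic curve over $k(t)$ obtained by pulling back the Jacobian of $f$ along $f\circ h_i$,
and put $P_i=P\circ h_i\in E_i(k(t))$.
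The Lie algebra of the Jacobian of a fiber is identified with the tangent line of the fiber at any of its points.
Thus $\eta_i=\omega(\,\cdot\,,dh_i/dt)$ is an invariant differential on $E_i$,
and it is nonzero because $f\circ h_i$ is nonconstant.
By Lemma \ref{sequence}, the points $P_i$ have infinite order,
and the $j$-invariants of the $E_i$ have pairwise distinct positive degrees.
Choose $t_0\in\Q$ such that $h_1(t_0),\dots,h_N(t_0)$ lie on smooth fibers of both fibrations,
and such that every $\eta_i$ is nonzero at $t_0$.

Fix $p\in\Sigma$. For $r\in K_p$ close to $t_0$, put
\begin{equation*}
\lambda_i(r)=\eta_i(\log P_i(r))\in K_p,
\end{equation*}
where the logarithm is taken in each factor of $K_p$.
We claim that, for a suitable such $r$, the elements $\lambda_1(r),\dots,\lambda_N(r)$ form a $\Q_p$-basis of $K_p$.
Let $\sigma$ run over the $N$ homomorphisms of $\Q_p$-algebras $K_p\to\Qbar_p$, and put $T_\sigma=\sigma(r)-t_0$.
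Then $\sigma(\lambda_i(r))=\lambda_{i,\sigma}(T_\sigma)$,
where $\lambda_{i,\sigma}$ is the power series giving the $p$-adic logarithm of $P_i^{\sigma}$ at $t_0$.
By Proposition \ref{independence}, for each $\sigma$ the Taylor coefficients of the vector
$(\lambda_{1,\sigma},\dots,\lambda_{N,\sigma})$ span $\Qbar_p^{\,N}$.
We can therefore select one coefficient for each $\sigma$ so as to obtain a basis.
It follows that
\begin{equation*}
\det\bigl(\lambda_{i,\sigma}(T_\sigma)\bigr)_{i,\sigma}
\end{equation*}
is a nonzero power series in the independent variables $T_\sigma$.
These variables form a system of linear coordinates on $K_p\otimes_{\Q_p}\Qbar_p$,
so the series does not vanish identically on a neighborhood of $t_0$ in $K_p$.
This proves the claim. Let $r_p$ be such a value of $r$.

Choose a positive integer $M$ so divisible that, for all $p\in\Sigma$ and all $i\le N$,
the point $M\,P(y)$ lies in the domain where $\exp$ and $\log$ are mutually inverse
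whenever $y\in Y(K_p)$ is close to $h_i(r_p)$.
For such $y$ we have
\begin{equation*}
\varphi_{Mn}(y)=y+\exp\bigl(nM\log P(y)\bigr).
\end{equation*}
The right side is analytic in $y$ and in $n\in\Z_p$,
and its derivative with respect to $n$ at $n=0$ is the vertical vector $M\log P(y)$.
Hence there is a $\Q_p$-analytic map $\Psi_p$ to $Y(K_p)$,
defined near $(r_p,\mathbf{0})$ in $K_p\times\Z_p^N$, such that
\begin{equation*}
\Psi_p(r,\mathbf{n})=h_{M\mathbf{n}}(r)\qquad\text{for }\mathbf{n}\in\Z^N.
\end{equation*}
For these $\mathbf{n}$, each map in \eqref{word} after $h_1$ is \'etale at the point to which it is applied.
Thus $h_{M\mathbf{n}}$ extends to a $k$-curve.

We compute the differential of $\Psi_p$ at $(r_p,\mathbf{0})$.
Let $\xi=(dh_N/dt)(r_p)$. It is nonzero in every factor of $K_p$, since $r_p$ is close to $t_0$.
The variable $r$ contributes the submodule $K_p\,\xi$ of the tangent space of $Y(K_p)$.
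The quotient by this submodule is identified with $K_p$ by $\omega(\,\cdot\,,\xi)$.
The vectors $\partial\Psi_p/\partial n_i$ and $\xi$ are the images,
under the differential of $\psi^{e_N-e_i}$, of $M\log P_i(r_p)$ and $(dh_i/dt)(r_p)$ respectively.
Since $\psi^{\ast}\omega=a\,\omega$, we obtain
\begin{equation*}
\omega\Bigl(\frac{\partial\Psi_p}{\partial n_i},\,\xi\Bigr)=M\,a^{\,e_N-e_i}\,\lambda_i(r_p).
\end{equation*}
These $N$ elements span $K_p$ over $\Q_p$.
So $\Psi_p$ is a submersion at $(r_p,\mathbf{0})$, and its image contains a nonempty open set $\Omega_p$.
Finally, $\Z^N$ is dense in $\prod_{p\in\Sigma}\Z_p^N$.
Hence the points $h_{M\mathbf{n}}(r)$, with $\mathbf{n}\in\Z^N$ and $r\in K_\Sigma$,
are dense in $\prod_{p\in\Sigma}\Omega_p$.
\end{proof}

At the complex places one fibration is sufficient.
The next lemma is the usual argument with Betti coordinates (cf.\ \cite{C-L}).

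\begin{lemma}\label{complex}
Embed $k$ in $\C$.
Let $g$ be a $k$-curve on $Y$ whose image is not special for $f$,
and let $W\subset Y(\C)$ be a nonempty open set.
Then $(\varphi_n\circ g)(\proj^1(\C))$ meets $W$ for all large $n$.
\end{lemma}

\begin{proof}
Locally on $\proj^1(\C)$, away from the singular fibers,
write a complex logarithm of $P\circ g$ as $\lambda=\beta_1w_1+\beta_2w_2$.
Here $w_1,w_2$ is a basis of periods, and $\beta=(\beta_1,\beta_2)$ is real analytic with values in $\R^2$.
Since
\begin{equation*}
w_1\,d\beta_1+w_2\,d\beta_2=d\lambda-\beta_1\,dw_1-\beta_2\,dw_2
\end{equation*}
is a form of type $(1,0)$, the rank of $d\beta$ is $0$ or $2$ at each point.
By Lemma \ref{Manin}, $\beta$ is not constant on any open set.
So it is a local diffeomorphism on a dense open set.

Choose a point $r$ of this set such that the fiber through $g(r)$ contains a point $y\in W$.
Let $c\in\R^2/\Z^2$ be the coordinates of $y-g(r)$ with respect to $w_1,w_2$.
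For large $n$ there are points $r_n$, tending to $r$, with $n\beta(r_n)\equiv c \bmod \Z^2$.
Then $\varphi_n(g(r_n))$ tends to $y$.
\end{proof}

We now put the places together. Theorem \ref{main} is a special case of the following statement.

\begin{theorem}\label{curves}
Let $X$ be a smooth projective surface over a number field,
which is dominated over $\Qbar$ by an elliptic $K3$ surface.
Then the ground field has a finite extension $k$ with the following property.
For every nonzero finite \'etale $k$-algebra $K$ and every nonempty finite set $\Sigma$ of primes,
there is a nonempty open set $\Omega\subset X(K_\Sigma)$ such that the closure of
\begin{equation*}
\{\,g(r)\mid g\text{ is a $k$-curve on }X,\ r\in\proj^1(K)\,\}
\end{equation*}
in $X(K_\infty)\times X(K_\Sigma)$ contains $X(K_\infty)\times\Omega$.
\end{theorem}

\begin{proof}
By Theorem \ref{cover} there is a dominant rational map $\pi:Y\dashrightarrow X$ over $\Qbar$,
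where $Y$ is as at the beginning of this section.
Take $k$ as above, and large enough for $\pi$ to be defined over it.
By Lemma \ref{special} there is a dense open $k$-subvariety $Y^{\circ}\subset Y$
on which $\pi$ is defined and \'etale,
and which meets neither the singular fibers of $f$ nor the curves special for $f$.
The set $Y^{\circ}(K_\Sigma)$ is open and dense in $Y(K_\Sigma)$.
So the open set of Proposition \ref{padic} can be taken inside it; call it $\Omega'$.
Then $\Omega=\pi(\Omega')$ is a nonempty open subset of $X(K_\Sigma)$.

Let $V_\infty\subset X(K_\infty)$ and $V_\Sigma\subset\Omega$ be nonempty open sets,
the first being a product over the factors of $K_\infty$.
Let $W_\infty$ and $W_\Sigma$ be their inverse images in $Y^{\circ}(K_\infty)$ and $\Omega'$.
Both are nonempty and open; for $W_\infty$ this holds because $\pi(Y^{\circ}(\C))$ is dense in $X(\C)$.
By Proposition \ref{padic} there are a $k$-curve $g$ on $Y$ and a point $r_\Sigma\in\proj^1(K_\Sigma)$
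with $g(r_\Sigma)\in W_\Sigma$.
The image of $g$ meets $Y^{\circ}$, so it is not special for $f$.

Take $n=m!$ with $m$ large.
The point $P(g(r_\Sigma))$ belongs to a profinite group,
namely the group of $K_\Sigma$-points of the Jacobian of its fiber.
Hence $nP(g(r_\Sigma))$ tends to zero, and $\varphi_n(g(r_\Sigma))\in W_\Sigma$.
Applying Lemma \ref{complex} to each factor of $K_\infty$,
we find $r_\infty\in\proj^1(K_\infty)$ with $(\varphi_n\circ g)(r_\infty)\in W_\infty$.
By weak approximation on $\proj^1$, there is $r\in\proj^1(K)$ so close to $(r_\infty,r_\Sigma)$
that $(\varphi_n\circ g)(r)$ lies in $W_\infty\times W_\Sigma$.
The $k$-curve $\pi\circ\varphi_n\circ g$ then sends $r$ into $V_\infty\times V_\Sigma$.
\end{proof}

To deduce Theorem \ref{main}, let $K$ be a field, let $\Sigma$ contain the primes below $S$,
and project $\Omega$ to $\prod_{v\in S}X(K_v)$.

A $K3$ surface of Picard number at least $5$ is elliptic, since its N\'eron--Severi lattice represents zero.
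This applies in particular to the $K3$ cover of an Enriques surface.

\begin{corollary}\label{Enriques}
The conclusion of Theorem \ref{main} holds for every $K3$ surface of geometric Picard number at least $5$,
and for every Enriques surface.
\end{corollary}

Every $p$-adic field containing $k$ is a completion of a finite extension $K_0$ of $k$.
Taking $K=K_0^n$ in Theorem \ref{curves}, we obtain the following.

\begin{corollary}\label{tuples}
Let $X$ and $k$ be as in Theorem \ref{curves}.
Let $p$ be any prime, let $k'$ be a finite extension of $\Q_p$ containing $k$, and let $n\ge1$.
Then the $n$-tuples of points lying on a common rational curve defined over $k$
are dense in some nonempty open subset of $X(k')^n$.
\end{corollary}

Thus, although its rational curves are rigid, an elliptic $K3$ surface has enough of them
to approximate an open set of configurations of any number of points, at any prime.

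\end{document}
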